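\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Failure of planarity for self-shrinkers in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ilmanen's planarity conjecture, proved by Brendle, says that a properly embedded self-shrinker in \(\R^3\) which is diffeomorphic to \(\R^2\) must be flat. We show that the corresponding statement is false in every sufficiently high dimension. For all large \(p\) and \(q\) we construct a non-flat, properly embedded, \(SO(p)\times SO(q)\)-invariant self-shrinker in \(\R^{p+q+1}\) which is diffeomorphic to \(\R^{p+q}\). It is obtained by perturbing a folded plane which solves an anisotropic limit problem in \(\R^3\).
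\end{abstract}

\maketitle

\section{Introduction}

A hypersurface \(\Sigma\subset\R^{n+1}\) is a \emph{self-shrinker} if it is critical for the Gaussian area \(\int_\Sigma e^{-|X|^2/4}\), or equivalently if \(\sqrt{-\tau}\,\Sigma\), \(\tau<0\), is a mean curvature flow. Self-shrinkers model the singularities of the flow \cite{Hui90}, and the hyperplane models its regular points. It is therefore a basic question whether the hyperplane can be recognised from its topology alone.

In \(\R^3\) it can. Answering two questions of Ilmanen \cite{Ilm03}, Brendle \cite{Bre16} showed that the plane, the round cylinder and the round sphere are the only properly embedded self-shrinkers of genus zero. In higher dimensions, a properly embedded self-shrinking \(\R^n\) is known to be flat if it is an entire graph \cite{EH89,Wan11}, if it is rotationally symmetric \cite{KM14}, or if its mean curvature has a sign \cite{CM12}. Non-flat immersed examples exist \cite{DK17}. As far as we know, the embedded question has been open for every \(n\geq3\). We answer it for all large \(n\).

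\begin{thm}\label{thm:main}
There exists \(p_0\) such that for all \(p,q\geq p_0\) there is a smooth, properly embedded, \(SO(p)\times SO(q)\)-invariant self-shrinker \(\Sigma\subset\R^{p+q+1}\) such that:
\begin{enumerate}[(1)]
\item \(\Sigma\) is diffeomorphic to \(\R^{p+q}\), but is not a hyperplane;
\item outside a compact set, \(\Sigma\) is a graph over \(\R^{p+q}\) with slope at most \(1/10\), and it is smoothly asymptotic to a cone.
\end{enumerate}
\end{thm}

In particular, the Bernstein theorem of \cite{EH89,Wan11} does not extend to embedded copies of \(\R^n\) that are graphical only outside a compact set. We also obtain a singularity which has no effect on the topology of the flow.

\begin{cor}\label{cor:flow}
For all large \(n\) there is a mean curvature flow \(\{M_\tau\}_{\tau\in\R}\) in \(\R^{n+1}\) with exactly one singular point, at time \(0\), such that \(M_\tau\) is a smooth proper embedding of \(\R^n\) for every \(\tau\neq0\).
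\end{cor}

We work with the same symmetry as the recent paper of Diederen \cite{Die26}, where \(SO(p)\times SO(q)\)-symmetry is used to produce a change of topology that cannot occur for surfaces in \(\R^3\). Our argument resembles that paper in reading off the topology in the orbit space, and in controlling a graphical profile curve by counting its critical points and placing barriers on its gradient. We add one further dimension and let \(p,q\to\infty\). The Gaussian weight on the orbit space then converges to an \emph{anisotropic} Gaussian on \(\R^3\), and we show that Brendle's theorem fails for this weight.

Shooting for the profile curve of a self-shrinker goes back to Angenent \cite{Ang92}; see \cite{DLN,Rie} for later developments. The folded profile is reminiscent of Hsiang's minimal hyperspheres \cite{Hsi83}. Palasek \cite{Pal26} recently showed that uniqueness fails in genus one in \(\R^3\). The higher dimensional question for spheres is recorded in \cite{CLW}, and we do not address it here.

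\subsection{Overview}
In Section \ref{sec:prelim} we derive the limit problem and the equations for its surfaces of revolution. In Section \ref{sec:fold} we find a folded plane by shooting. The rotational symmetry of the limit problem is lost for finite \(p\) and \(q\), so we need to know that the folded plane has no Jacobi fields which break this symmetry. We prove this in Section \ref{sec:nondeg}, and it is the reason for the explicit constants in Section \ref{sec:fold}. These constants only require the evaluation of elementary functions; no differential equation is solved numerically in the proofs. In Section \ref{sec:finite} we return to finite dimensions and prove Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{\(SO(p)\times SO(q)\)-invariant self-shrinkers}
Write points of \(\R^p\times\R^q\times\R\) as \((x_1,x_2,\xi)\). Let \(L_1=\sqrt{2(p-1)}\), \(L_2=\sqrt{2(q-1)}\) and \(\eta_i=|x_i|-L_i\). The orbit space is \(Q_L\times\R\), where \(Q_L=\{\eta\in\R^2:\eta_i\geq-L_i\}\). A surface \(S\) in the orbit space generates a hypersurface whose Gaussian area is a constant multiple of \(\int_Se^{-F_L}\), where
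\begin{equation}\label{eq:weight}
F_L=\frac{\xi^2}{4}+f_L(\eta),\qquad f_L(0)=0,\qquad \partial_if_L=\frac{\eta_i}{2}\Big(1+\frac{L_i}{L_i+\eta_i}\Big).
\end{equation}
Away from \(\partial Q_L\times\R\), this hypersurface is a self-shrinker exactly when \(S\) is critical for \(\int e^{-F_L}\). We then call \(S\) \emph{\(F_L\)-minimal}. As \(L_1,L_2\to\infty\), the function \(F_L\) converges smoothly on compact sets to
\[
F_\infty=\xi^2/4+|\eta|^2/2 .
\]

\subsection{Profile curves of the limit problem}
Consider a surface of revolution \(|\eta|=u(\xi)\). Primes denote derivatives in \(\xi\). Let \(\alpha=\arctan u'\), and let \(\kappa=(\sin\alpha)'\) be the curvature of the profile curve. The surface is \(F_\infty\)-minimal when
\begin{equation}\label{eq:profile}
\kappa=\tfrac12\xi\sin\alpha+(u^{-1}-u)\cos\alpha .
\end{equation}
Throughout the paper we write
\[
y=u^2,\qquad r=uu',\qquad D=\cos^2\alpha=\frac{y}{y+r^2},\qquad Z=2-y+\frac{\xi r}{2}.
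\]
Equation \eqref{eq:profile} gives
\begin{equation}\label{eq:system}
y'=2r,\qquad r'=\frac ZD-1,\qquad Z'=\frac{\xi Z}{2D}-\frac{\xi+3r}{2},\qquad \kappa=\frac{(Z-1)\cos\alpha}{u}.
\end{equation}
Where \(\kappa=0\) we have \(\kappa'=-(\frac12+\frac1y)\sin\alpha\). So \emph{on an increasing arc, once \(\kappa\leq0\), the curvature is negative from then on}. Unless \(u\equiv1\), every critical point of \(u\) is a non-degenerate maximum with \(u>1\) or a non-degenerate minimum with \(u<1\).

For \(t<0\), let \(u_t\) be the solution that leaves the axis orthogonally at \(\xi=t\), continued for as long as it is a positive graph. Let \(S_t\) be the surface it generates. Near the axis, \(y\) is a smooth function of \((\xi,t)\), and \(r\) takes the value \(r_0=4/|t|\) at \(\xi=t\).

\subsection{Amplitude and phase}
Set \(\omega=ue^{(1-y)/2}\leq1\), and define
\[
V=\operatorname{sgn}(u-1)\sqrt{1-\omega^2},\qquad U=\omega\sin\alpha,\qquad \Omega=\frac{\omega(u-u^{-1})}{V},\qquad \nu=\frac{\Omega}{\cos\alpha}.
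\]
Then \eqref{eq:profile} becomes \(V'=\nu U\), \(U'=\frac12\xi U-\nu V\). In Pr\"ufer coordinates \(V=\rho\cos\theta\), \(U=-\rho\sin\theta\), this reads
\begin{equation}\label{eq:prufer}
\theta'=\nu+\frac\xi4\sin2\theta,\qquad(\log\rho)'=\frac\xi2\sin^2\theta,\qquad \frac1D=1+\frac{\rho^2\sin^2\theta}{1-\rho^2}.
\end{equation}
We have \(\rho=1\) and \(\theta=-\pi\) on the axis. After that, the solution continues for as long as \(\rho\) stays away from \(1\). The amplitude \(\rho\) decreases for \(\xi<0\) and increases for \(\xi>0\). Moreover \(|\sin\alpha|\leq\rho\), with equality where \(u=1\).

\begin{lem}\label{lem:frequency}
The function \(\Omega\) is decreasing in \(u\), and equals \(\sqrt2\) at \(u=1\). If \(y\leq2.1\), then \(1.15\leq\Omega\leq\sqrt2-V/3\) and \(\nu\leq1.453/\sqrt{1-\rho^2}\).
\end{lem}
\begin{proof}
With \(x=y-1\) we have \(2/\Omega^2=2(e^x-1-x)/x^2=\int_0^12(1-\sigma)e^{\sigma x}d\sigma\). This gives the monotonicity and the lower bound. By Jensen's inequality it also gives \(\Omega\leq\sqrt2e^{-z}\), where \(z=x/6\). The expression \(\Omega+V/3=\Omega+xe^{-x/2}/(3\Omega)\) is increasing in \(\Omega\geq1\). It is therefore at most \(\sqrt2(e^{-z}+ze^{-2z})\leq\sqrt2\). Finally, \(\nu\sqrt{1-\rho^2}=\Omega\sqrt{1-V^2}\leq\sqrt{2+1/9}\).
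\end{proof}

A \emph{quarter turn} is an arc on which \(\theta\) runs between consecutive multiples of \(\pi/2\). Given \(\bar\rho<1\), put \(K=\bar\rho^2/(1-\bar\rho^2)\) and
\[
I^+(\bar\rho)=\frac{\pi}{\sqrt2}\sqrt{1+K/2},\qquad I^-(\bar\rho)=I^+(\bar\rho)+\frac{\bar\rho}{3}\sqrt{1+K/3}.
\]
On a quarter turn with \(\theta'>0\), \(y\leq2.1\) and \(\rho\leq\bar\rho\), Lemma \ref{lem:frequency} and Jensen's inequality give
\begin{equation}\label{eq:quarter}
\int\nu\,d\theta\leq I^+(\bar\rho)-\frac{\min\rho}{3}\quad\text{if }u\geq1,\qquad\quad \int\nu\,d\theta\leq I^-(\bar\rho)\quad\text{if }u\leq1 .
\end{equation}

\section{Construction of a folded plane}\label{sec:fold}

When they exist, let \(\xi_1=-\ell\) be the first critical point of \(u_t\), let \(\xi_2\) be the second, and let \(\xi_3\) be the first point after \(\xi_2\) where \(u=1\). At these points \(\theta\) equals \(0\), \(\pi\) and \(3\pi/2\). We write \(Y=y(\xi_1)\) and \(\rho_i=\rho(\xi_i)\), and we call the arc over \([t,\xi_1]\) the \emph{cap}. We say that
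\begin{itemize}
\item \(t\in\Ac\) if \(u_t\) has at least three critical points;
\item \(t\in\Bc\) if \(u_t\) has exactly two, and then reaches \(\alpha=\pi/2\) at a finite point;
\item \(t\in\Cc\) if \(u_t\) has exactly two, is defined on \((t,\infty)\), and has \(\kappa>0\) on \([\xi_2,\infty)\).
\end{itemize}
The sets \(\Ac\) and \(\Bc\) are open. For \(\Bc\), note that \(\rho\) can only return to \(1\) where \(\xi>0\), so \(\kappa>0\) at the vertical tangent. If \(t\in\Cc\), then \(S_t\) is a properly embedded plane with a fold. The goal of this section is the following.

\begin{prop}\label{prop:fold}
There exist \(t_1\leq t_2\leq-\sqrt5\) such that \([t_1,t_2]\subset\Cc\), the point \(t_1\) is a limit from below of points of \(\Ac\), and \(t_2\) is a limit from above of points of \(\Bc\). For \(t\in[t_1,t_2]\) we have \(Y\leq2.1\), and at least one of the following holds:
\[
\textnormal{(I)}\quad\xi_3\geq1.35;\qquad\qquad\textnormal{(II)}\quad\ell>1.4\ \text{ and }\ Y<1.9 .
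\]
\end{prop}

\subsection{The cap}

\begin{lem}\label{lem:convex}
Let \(t\leq-\sqrt5\). Then \(\xi_1\) exists and is negative, and \(r\) is a convex decreasing function of \(\xi\) on the cap. If \(\lambda=\xi_1-t\), then
\begin{equation}\label{eq:cap}
Y\leq r_0\lambda,\qquad \ell\leq\frac{4-Y}{r_0},\qquad Y(Y-1)\leq r_0^2,\qquad Y\geq\frac{32}{t^2+12}.
\end{equation}
\end{lem}
\begin{proof}
Let \(a=-r'\), \(b=a-1\), \(M=y+r^2\) and \(\chi=2b(1+bD)/M\). By \eqref{eq:system},
\begin{equation}\label{eq:b}
bD=y-2-\xi r/2,\qquad D'=2r(1+bD)/M.
\end{equation}
Differentiating the first identity twice, we find that \(N=Dr''\) satisfies
\[
N=(\chi-\tfrac32)r-\tfrac12\xi a,\qquad N'=\Lambda-\Gamma r'',
\]
where \(\Lambda=a-\chi(a-4b\sin^2\alpha)\) and \(\Gamma=2r(1+2bD)/M-\xi/2\). On the axis \(N=0\), which gives \(b=6/t^2-1/2\leq0.7\) there.

Consider a point where \(r\geq0\), \(a>0\) and \(b\leq0.7\). We claim that \(-\xi\leq r\) implies \(\chi<1\). Indeed, \eqref{eq:b} then gives \(M\geq2+bD\). So \(\chi\geq1\) would force \(b>0\) and \(2b+bD(2b-1)\geq2\), whereas the left side is at most \(1.68\). If \(N=0\) and \(\chi\geq1\), then \(-\xi\leq r/a\leq r\), which contradicts the claim. Hence \(\chi<1\) wherever \(N=0\). Considering the cases \(b\leq0\) and \(b>0\) separately, we see that \(\Lambda>0\) there.

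On the axis this gives \((D'+\Gamma)r''=\Lambda>0\), so initially \(N>0\). While \(N\geq0\) and \(r>0\), the function \(b\) does not increase. Also \(a\) stays positive, since \(a=0\) would give \(N<0\). At a first zero of \(N\) we would have \(N'=\Lambda>0\), which is impossible. So \(N>0\) up to and including the first critical point, where \(a=Y-1>0\). By the claim, \(\xi\geq0\) would give \(N\leq0\). Therefore the critical point exists and \(\xi_1<0\).

By convexity \(Y=2\int r\,d\xi\leq r_0\lambda\), and \(\ell=4/r_0-\lambda\). The last two inequalities in \eqref{eq:cap} follow from \(r_0^2=\int_0^Ya\,dy\) and \(Y-1\leq a\leq6/t^2+1/2\).
\end{proof}

\begin{lem}\label{lem:capbounds}
Let \(t\leq-\sqrt5\).
\begin{enumerate}[(a)]
\item If \(Y\geq1.9\), then \(\ell\leq1.4\). If \(Y\geq2.1\), then \(\ell\leq1.11\).
\item If \(t=-\sqrt5\), then \(Y\geq2.1\).
\end{enumerate}
\end{lem}
\begin{proof}
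(a) Convexity gives \(Y-y\leq r(\xi_1-\xi)\). So by \eqref{eq:b},
\[
a\geq1+\tfrac12(1+r^2/y)(y+Y-4+\ell r).
\]
Also \(r^2=\int_y^Ya\,dy\), where \(a\geq Y-1\) is decreasing in \(y\). Suppose that the claim fails. Using these two facts alternately, we obtain the following lower bounds for the pair \((r^2,a)\), and finally for \(r_0^2\).
\[
\begin{array}{c|ccc|c}
 & y=1.8 & y=1.5 & y=1 & r_0^2\\ \hline
Y\geq1.9,\ \ell\geq1.4 & (0.09,\,1.06)&(0.408,\,1.18)&(0.998,\,1.29)&2.288\\
Y\geq2.1,\ \ell\geq1.11 & (0.33,\,1.317)&(0.725,\,1.404)&(1.427,\,1.516)&2.943
\end{array}
\]
Now \eqref{eq:cap} gives \(\ell<1.39\) and \(\ell<1.108\) respectively, a contradiction.

(b) Here \(r_0^2=3.2\). Let \(z=r/r_0\). We show that \(y>(1-z^2)(2.1-0.3z^2)\) for \(0<z<1\). This holds near the axis, because \(dy/d(z^2)=-3.2/a\) and \(a=1.7\) on the axis. At a first point of equality we would have
\[
b\geq\frac{4+3z^2}{12-3z^2}.
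\]
On the other hand, convexity gives \(\xi-t\geq y/(r_0+r)\). Hence \(bD\leq\frac{2+z}{2(1+z)}y-2(1-z)\), and at the point of equality
\[
b\leq\frac{(21+8z^2+3z^4)(2+21z-6z^2-3z^3)}{20(1+z)(21-3z^2)}.
\]
Together these two bounds say that
\[
1176-3612z+2466z^2+1083z^3-6z^4-333z^5+90z^6+225z^7-54z^8-27z^9\leq0 .
\]
The terms of degree at least three add up to at least \(744z^3\geq558z-186\). So the left side is at least \(990-3054z+2466z^2\), which is positive.
\end{proof}

By \eqref{eq:cap}, \(Y\to1\) as \(t\to-\infty\). There is therefore a smallest \(t_*\leq-\sqrt5\) at which \(Y=2.1\). For \(t\leq t_*\) we have \(Y\leq2.1\) and \(\rho_1=(1-Ye^{1-Y})^{1/2}\leq0.549\).

\subsection{A barrier for the gradient}

\begin{lem}\label{lem:barrier}
Let \((c,\xi_c)\) be one of the pairs \((0,0)\), \((\frac13,1.25)\), \((\frac25,1.55)\), \((\frac12,\sqrt6)\). Suppose that a solution of \eqref{eq:profile} has \(u'>0\), \(\xi\geq\xi_c\) and \(Z\geq2-c\) at some point. Then it goes on to reach \(\alpha=\pi/2\) at a finite point, without passing through a critical point.
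\end{lem}
\begin{proof}
While \(Z>1\) the curve is convex and increasing, and by \eqref{eq:system},
\[
\frac{dZ}{dy}=\frac{\xi^2(Z-1)}{8(y-2+Z)}+\frac{Z(y-2+Z)}{2y}-\frac34 .
\]
If \(Z=2-c\), then \(y>c\), and the right side has the sign of
\[
(2-4c)y^2+\big((1-c)\xi^2-10c+8c^2\big)y+4c^2(2-c).
\]
This is positive for each of the four pairs, so \(Z>2-c\) from then on. Suppose that \(\alpha\) never reaches \(\pi/2\). Then \(u\to\infty\). For \(y\geq1\), the right side of the equation for \(dZ/dy\) has \(Z\)-derivative at least \(1/2\), so \(Z\) grows exponentially in \(y\). Eventually \(\xi u'\geq4u\), and \(\kappa\geq\frac14\xi\sin\alpha\) is bounded away from zero. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:trichotomy}
If \(u_t\) has at least two critical points, then \(t\in\Ac\cup\Bc\cup\Cc\).
\end{lem}
\begin{proof}
Let \(t\notin\Ac\cup\Bc\). Suppose that \(\kappa\leq0\) somewhere after \(\xi_2\). Then \(u\) is concave and increasing for all larger \(\xi\), and by \eqref{eq:profile} we have \(\bar u=u(\bar\xi)>1\) at some such \(\bar\xi>0\). For \(\xi\geq2\bar\xi\), concavity gives \(\xi u'/2\leq u-\bar u\). So \(u''\leq\bar u^{-1}-\bar u<0\), which contradicts \(u'>0\). Hence \(\kappa>0\) after \(\xi_2\), and \(u\to\infty\). Lemma \ref{lem:barrier} with \(c=0\) gives \(\xi u'<2u\), so \(u\) is defined for all \(\xi>t\).
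\end{proof}

\subsection{The length of the fold}

\begin{lem}\label{lem:length}
Let \(t\leq t_*\) belong to \(\Ac\cup\Cc\), and suppose that \(\ell\leq1.4\).
\begin{enumerate}[(a)]
\item We have \(\rho(0)\geq\rho_1e^{-\delta(\ell)}\), where \(\delta(\ell)=\frac12\int_0^\ell(\ell-s)\min(1,1.7s)^2ds\). Here \(\delta(1.4)<0.26\) and \(\delta(1.11)<0.134\).
\item If \(\xi_2\leq0.93\), then \(\xi_2+\ell\geq2.03\).
\item If \(\xi_3\leq1.35\), then \(\xi_2\leq0.626\). If \(\xi_3\leq1.62\), then \(\xi_2<0.92\).
\end{enumerate}
\end{lem}
\begin{proof}
We number the quarter turns starting from \(\xi_1\). On the first three we have \(\theta'>0\) whenever \(|\xi|\leq2\), by Lemma \ref{lem:frequency}.

(a) On the part of the first quarter turn where \(\xi\leq0\), we have \(\theta'\leq\nu\leq\sqrt{2/(1-\rho_1^2)}\leq1.7\). Now integrate \eqref{eq:prufer}.

(b) On \([\xi_1,\xi_2]\) we have \(\rho\leq\rho_1e^{0.93^2/4}\leq0.682\), so \(\nu<2\). Hence \(\theta'<2\) on the part of the second quarter turn where \(\xi\geq0\). It follows that the first quarter turn ends before \(\xi=0.15\), and that \(\sin\theta\leq2(\xi_2-\xi)\) for \(0\leq\xi\leq\xi_2\). So \(\rho\leq1.006\rho_1\) on the first quarter turn. On the second,
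\[
\rho\leq\rho_1\exp\Big(\frac12\int_0^{0.93}(0.93-s)\min(1,2s)^2ds\Big)\leq1.098\rho_1 .
\]
Thus \(\theta'\leq1.74\) on the first quarter turn. The second then lies in \(\xi\geq-0.5\), and has \(\theta'\leq1.83+0.125\). In particular \(\theta'\leq2\) on both. By \eqref{eq:quarter} and an integration by parts,
\[
\int_0^\pi\theta'd\theta=\int_0^\pi\nu\,d\theta-\frac14\int_{\xi_1}^{\xi_2}\sin^2\theta\,d\xi\leq I^+(1.006\rho_1)+I^-(1.098\rho_1)-\frac{0.77\rho_1}{3}-\frac\pi{16}.
\]
The right side is increasing in \(\rho_1\), and is less than \(4.855\) at \(\rho_1=0.549\). By the Cauchy--Schwarz inequality, \(\xi_2-\xi_1=\int d\theta/\theta'\geq\pi^2/4.855>2.03\).

(c) If \(\rho\leq\bar\rho\) on the third quarter turn, the same argument gives
\[
\xi_2\leq\xi_3-\frac{\pi^2/4}{I^-(\bar\rho)+\xi_3/4}.
\]
If \(\xi_3\leq1.25\), we can take \(\bar\rho=0.82>\rho_1e^{1.25^2/4}\). Then \(I^-<3.52\) and \(\xi_2\leq0.61\). If \(\xi_3\geq1.25\), Lemma \ref{lem:barrier} gives \(\xi_3u'(\xi_3)<4/3\), so we can take \(\bar\rho=0.73\). Then \(I^-<3.07\), and both claims follow.
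\end{proof}

\subsection{Shooting}

\begin{lem}\label{lem:ends}
All sufficiently negative \(t\) belong to \(\Ac\), and \(t_*\notin\Ac\cup\Cc\).
\end{lem}
\begin{proof}
The Hermite operator \(-\partial_\xi^2+\frac12\xi\partial_\xi\) has eigenvalues \(0,\frac12,1,\dots\). Fix \(X\) so large that it has three Dirichlet eigenvalues below \(1.19\) on \((-X,X)\). As \(t\to-\infty\) we have \(\rho_1\to0\). So for very negative \(t\), the solution \(u_t\) is defined up to \(X\) and has \(\nu\geq1.3\) on \((t,X]\). By \eqref{eq:prufer}, \(\theta\) is at least the phase of the solution of
\[
v''-\tfrac12\xi v'+1.69v=0,\qquad v(t)=-1,\quad v'(t)=0.
\]
The function \(v'\) solves the Hermite equation with eigenvalue \(1.19\). By Sturm's oscillation theorem it has three zeros in \((t,X)\). Hence \(t\in\Ac\).

Now suppose that \(t_*\in\Ac\cup\Cc\). Then \(\ell\leq1.11\) and \(\rho_1>0.548\). Lemma \ref{lem:length} gives
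\[
\rho_2\geq\rho(0)\geq0.479,\qquad \xi_2\geq0.92,\qquad \xi_3>1.62.
\]
By Lemma \ref{lem:barrier} with \(c=2/5\) we have \(u'(\xi_3)<1.2/1.62\), so \(\rho_3<0.596\). Therefore \(\theta'\leq1.81+\xi/4\) on the third quarter turn. Writing \(\sigma=\theta-\pi\), we deduce that \(\xi\geq0.92+\sigma/2.3\), and hence that \(\xi/\theta'\geq0.45+\sigma/6\). So
\[
\log\frac{\rho_3}{\rho_2}\geq\frac12\int_0^{\pi/2}\Big(0.45+\frac\sigma6\Big)\sin^2\sigma\,d\sigma>0.24 .
\]
This gives \(\rho_3>0.6\), a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
Let \(t_2\leq t_*\) be the infimum of the complement of \(\Ac\cup\Cc\). We first check that \(u_{t_2}\) has two critical points. Let \(t<t_2\). For \(\xi\geq0\) we have \(\theta'\geq1.15\) on the first quarter turn and \(\theta'\geq\sqrt2-\xi/4\) on the second, so \(\xi_2\leq3.5\). If \(\xi_2\leq1.25\), then \(\rho_2\leq0.82\). Otherwise \(y(\xi_2)\geq1/3\) by Lemma \ref{lem:barrier}, and the same bound holds. So \(\rho\leq0.82\) on \([\xi_1,\xi_2]\), and the second critical point survives as \(t\uparrow t_2\).

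By Lemma \ref{lem:trichotomy}, a neighbourhood of \(t_2\) lies in \(\Ac\cup\Bc\cup\Cc\). Since \(\Ac\) and \(\Bc\) are open, \(t_2\) belongs to \(\Cc\) and is a limit from above of points of \(\Bc\). We take \(t_1=\sup(\Ac\cap(-\infty,t_2))\).

Finally, let \(t\in[t_1,t_2]\) and suppose that \(\xi_3<1.35\). If \(\ell\leq1.4\), then parts (b) and (c) of Lemma \ref{lem:length} give \(\ell\geq2.03-0.626>1.4\), which is absurd. So \(\ell>1.4\), and \(Y<1.9\) by Lemma \ref{lem:capbounds}.
\end{proof}

\section{Non-degeneracy of the folded plane}\label{sec:nondeg}

In this section we fix \(t\in[t_1,t_2]\). Let \(\vartheta\) be the polar angle of \(\eta\). A variation \(w(\xi)\cos j\vartheta\) or \(w(\xi)\sin j\vartheta\) of the radius \(u\) is a Jacobi field of \(S_t\) when
\begin{equation}\label{eq:jacobi}
\Dc w+\Big(1-\frac{j^2-1}{y}\Big)w=0,\qquad\text{where}\quad \Dc w=(Dw')'-\frac\xi2w'=\frac{(WDw')'}{W}
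\end{equation}
and \(W=ue^{-F_\infty}\cos\alpha\). Its normal speed has amplitude \(w\cos\alpha\). For \(j\geq1\), smoothness at the axis implies that \(w\) is bounded there. We say that such a solution has \emph{finite energy} if \(\int W(Dw'^2+w^2)\,d\xi<\infty\).

\begin{prop}\label{prop:nondeg}
For \(j\geq1\), equation \eqref{eq:jacobi} has no non-trivial solution of finite energy. For \(j\geq2\), a non-trivial solution that is smooth at the axis has no zeros in \((t,\infty)\).
\end{prop}

We use the usual comparison principle. Suppose that \(\Dc+P\) has a positive supersolution \(k\) on an open interval. Let \(w\) be a solution of finite energy on a subinterval, which vanishes at each end of the subinterval other than \(t\) and \(\infty\). Then
\[
0=\int W(Dw'^2-Pw^2)\geq-\int Ww^2\,\frac{\Dc k+Pk}{k}.
\]
So \(w=0\) if \(k\) is a strict supersolution somewhere on the subinterval. Cutting off near the axis produces no error in the limit, because \(WD=O((\xi-t)^2)\).

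\begin{lem}\label{lem:high}
Proposition \ref{prop:nondeg} holds for \(j\geq2\).
\end{lem}
\begin{proof}
Let \(k=\frac12(3+\log3+y-\log y)\) for \(\xi\geq\xi_3\), and extend \(k\) by a constant to a \(C^1\) function on \((t,\infty)\). For \(\xi<\xi_3\) we have \(y\leq2.1\), so \(\Dc k+(1-3/y)k<0\). For \(\xi>\xi_3\) we have \(\Dc u=u^{-1}-u+D'u'\leq u^{-1}-u\), since \(\kappa>0\). Hence \(\Dc k\leq1+1/y-(u-u^{-1})^2=3-y\), and
\[
\Dc k+(1-3/y)k\leq(3-y)(y-k)/y\leq0 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:onezero}
A non-trivial solution of finite energy with \(j=1\) has exactly one zero.
\end{lem}
\begin{proof}
The function \(WDw'\) tends to zero at both ends, so \(\int Ww=0\) and \(w\) has a zero. If \(w\) had two zeros, then one of its nodal intervals would lie in one of the three intervals on which \(u\) is monotone. It therefore suffices to show that \((\sqrt2+u)|u'|\) is a strict supersolution on each of these. From \eqref{eq:profile} and \eqref{eq:system} we have \(\Dc u'=-(\frac12+\frac1y)u'\) and \(\Dc r=-\frac32r+2\kappa\sin\alpha\). Thus
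\[
(\Dc+1)\big((\sqrt2+u)u'\big)=\frac{2u'}{u}\big((Z-1)D-B\big),\qquad B=\frac y4+\frac1{\sqrt2}\Big(\frac1u-\frac u2\Big).
\]
We have \(B-\frac12=(y-2)(u-\sqrt2)/(4u)\geq0\). Elementary estimates also give \(B\geq0.6\) for \(u\leq1\), \(y-1+B\geq0.6u\) for \(u\geq1\), and \(B\geq1-y/2\) for all \(u\).

Where \(\xi r\leq0\) we have \((Z-1)D\leq\max(0,1-y)<B\). This includes the cap. Where \(\xi r>0\), we have \(Z<2-c\) whenever \(|\xi|\geq\xi_c\). On the last arc this is Lemma \ref{lem:barrier}. On the decreasing arc it is the same lemma applied to \(u(-\xi)\), which goes on to a critical point at \(\ell\).

Suppose that \((Z-1)D\geq B\) at a point with \(\xi r>0\). Then \(Z\geq3/2\), so \(|\xi|<\sqrt6\). Moreover,
\[
\tfrac12|\xi|\,u\,|u'|=y-2+Z\geq y-1+B+Bu'^2 .
\]
This implies \(\xi^2\geq16B(y-1+B)/y\geq4\), and so \(Z<8/5\). If \(u\leq1\), this contradicts \(B\geq0.6\). If \(u\geq1\), the displayed inequality gives \(u'^2\geq0.24\), so \(Z-1\geq B(1+u'^2)\geq0.62\). This is again a contradiction.
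\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondeg}]
It remains to exclude a solution \(w\) with \(j=1\) and exactly one zero. The function \(g=WDw'\) satisfies \(g'=-Ww\) and tends to zero at both ends, so it has no zeros. Therefore \(\psi=-g'/g\) is finite on \((t,\infty)\). It solves the Riccati equation
\begin{equation}\label{eq:riccati}
\psi'=\psi^2+(1-\xi\psi/2)/D .
\end{equation}
We show by comparison with subsolutions that \(\psi\) blows up. A function \(\phi\) is a subsolution if and only if
\[
u'^2\,(\xi\phi/2-1)\leq E[\phi]:=\phi^2-\phi'+1-\xi\phi/2 .
\]
We need a bound for the slope of the cap. Let \(\Delta=\xi_1-\xi\). By Lemma \ref{lem:convex}, both \(r/\Delta\) and \(r/|\xi|\) increase towards the axis. Since \(y=2\int_t^\xi r\) and \(u'^2=r^2/y\), we obtain on the cap
\begin{equation}\label{eq:capslope}
u'^2\leq\frac{4\xi^2}{t^2(t^2-\xi^2)}\qquad\text{and}\qquad u'^2\leq\frac{r_0}{\lambda}\,\frac{\Delta^2}{\lambda^2-\Delta^2}.
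\end{equation}

\smallskip
\noindent{\bf Case I: \(\xi_3\geq1.35\).} On \((-2,0]\) let \(x=\xi^2/4\) and \(\phi=\xi(1-x/3)/(1-x)\). The subsolution inequality is
\[
u'^2(1-x)(3x-1-\tfrac23x^2)\leq\tfrac23x^2(1-\tfrac x3).
\]
Since \((1-x)(3x-1)\leq x^2\), it holds when \(u'^2\leq4/9\). This covers \([\xi_1,0]\), where \(|\sin\alpha|\leq0.549\). On the cap \(u'^2\leq3.2x/(5-4x)\) by \eqref{eq:capslope}, so we need \(72-213x+179x^2-28x^3\geq0\) on \([0,1]\). At \(x=0.7\) this cubic has value \(1.006\) and derivative \(-3.56\). Its second derivative is at least \(190\), so it is positive. As \(\phi\to-\infty\) at \(-2>t\), we conclude that \(\psi(0)\geq0\).

Next we claim that \(u'^2\leq0.81\xi^2\) for \(\xi\geq1.2\). On \([0,\xi_3]\) we have \(|\sin\alpha|\leq\rho_3\), so \(|u'|\leq u'(\xi_3)<4/(3\xi_3)<1\) by Lemma \ref{lem:barrier}. For \(\xi\geq\xi_3\), the same lemma gives \(\xi r<2(y-\frac13)\). Hence \(y-\frac13\leq\frac23(\xi/\xi_3)^4\) and \(u'^2\leq\frac83\xi^2/\xi_3^4\), which proves the claim.

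On \([0,\infty)\) let \(\phi=\xi+\xi^3/6+\xi^5/20\). Then \(E[\phi]=\frac{37}{360}\xi^6+\frac1{60}\xi^8+\frac1{400}\xi^{10}\), and \(\xi\phi\leq2\) for \(\xi\leq1.2\). With \(X=\xi^2\),
\[
\frac{E[\phi]}{X}-0.81\Big(\frac{\xi\phi}2-1\Big)=0.81-0.405X+\frac{127}{3600}X^2-\frac{43}{12000}X^3+\frac{X^4}{400}.
\]
At \(X=3\) this has value \(0.01825\) and derivative of size less than \(0.021\). Its second derivative always exceeds \(0.066\), so it is positive. Hence \(\phi\) is a subsolution and \(\psi\geq\xi^5/20\). For large \(\xi\), \eqref{eq:riccati} then gives \(\psi'\geq\psi^2/2\), and \(\psi\) blows up.

\smallskip
\noindent{\bf Case II: \(\ell>1.4\) and \(Y<1.9\).} Here \(\rho_1^2<0.2276\). By \eqref{eq:cap}, we have \(\lambda\geq8|t|/(t^2+12)\) and \(\lambda\geq|t|/4\). As \(|t|=\ell+\lambda\), it follows that \(|t|>2.49\) and \(\lambda\geq1.09\).

On \((-2.49,-1.41]\) let \(x=\xi+2.49\). On the cap \(\Delta\leq1.09-x\), so by \eqref{eq:capslope},
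\[
D\geq\frac{x(2.18-x)}{1.1881+0.474(1.09-x)^2}\geq\min(1.2x,\,0.75).
\]
The last bound also holds off the cap, where \(D\geq1-\rho_1^2\). For \(\phi=0.5-2.05/x\), the subsolution inequality is \(DG\geq xH\), where
\[
G=2.1525-2.05x+0.25x^2>0,\qquad H=2.55225-2.6475x+0.25x^2 .
\]
The polynomial \(1.2G-H\) has positive coefficients. At \(x=0.8\) the cubic \(0.75G-xH\) exceeds \(0.028\) and has derivative of size less than \(0.04\). Its second derivative exceeds \(4\) on our interval, so it is positive there. Hence \(\psi(-1.41)\geq\phi(-1.41)>-2/1.41\).

Where \(\xi\psi=2\), equation \eqref{eq:riccati} gives \((\xi\psi)'=3\psi\). So the inequality \(\xi\psi\leq2\) is preserved for \(\xi<0\), and \(\xi\psi\geq2\) is preserved for \(\xi>0\). Suppose that \(\psi(1.01)<2/1.01\). Then \(\xi\psi\leq2\) on \([-1.41,1.01]\), and so \(\psi'\geq\psi^2+1-\xi\psi/2\) there. With \(\mu=\sqrt3/2\), the angle \(\Theta=\arctan((\psi-\xi/4)/\mu)\) satisfies \(\Theta'\geq\mu-\xi^2/(16\mu)\). It therefore increases by more than \(2.003\) on this interval. But our bounds at the two ends say that \(\Theta(-1.41)>-0.889\) and \(\Theta(1.01)<1.107\). This contradiction shows that \(\psi(1.01)\geq2/1.01\).

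On \([1.01,1.72)\) let \(x=1.72-\xi\). By \eqref{eq:prufer} and concavity,
\[
D\geq1-0.2276\,e^{\xi^2/2}\geq\min(1.1x,\,0.45).
\]
For \(\phi=1.8/x-0.56\), the subsolution inequality is \(DG\geq xH\), where now
\[
G=1.44-2.016x+0.3136x^2>0,\qquad H=1.548-2.3816x+0.28x^2 .
\]
Again \(1.1G-H\) has positive coefficients. At \(x=0.53\) the cubic \(0.45G-xH\) exceeds \(0.013\) and has derivative of size less than \(0.02\), and its second derivative exceeds \(3\) on our interval. So \(\phi\) is a subsolution. Since \(\phi(1.01)<2/1.01\), the function \(\psi\) blows up at or before \(\xi=1.72\).
\end{proof}

\section{Return to finite dimensions}\label{sec:finite}

In this section we perturb the folded plane to an \(F_L\)-minimal surface. Since \(F_L\) is close to \(F_\infty\) only on compact sets, we solve the equation separately inside and outside a large cylinder, and match the two solutions on an annulus. The rotationally symmetric mode may be degenerate. We handle it using the change from \(\Ac\) to \(\Bc\) in Proposition \ref{prop:fold}.

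A graph \(\xi=h(\eta)\) is \(F_L\)-minimal when
\begin{equation}\label{eq:graph}
\operatorname{div}\Big(e^{-f_L}\frac{\nabla h}{v}\Big)+e^{-f_L}\frac{h}{2v}=0,\qquad v=\sqrt{1+|\nabla h|^2}.
\end{equation}
We call a solution \emph{shallow} if \(|\nabla h|\leq1/10\) and \(|h|\leq|\eta|/10\). For finite \(L\) we also require that it lifts to a smooth function of \((x_1,x_2)\). We regard functions on a circle \(|\eta|=R\) as functions of \(\vartheta\), with the \(C^{2,1/2}\) norm.

\begin{lem}\label{lem:exterior}
Let \(R\) be sufficiently large, and let either \(L_1,L_2\geq2R+2\) be finite or \(L=\infty\).
\begin{enumerate}[(a)]
\item Shallow solutions on \(Q_L\cap\{|\eta|\geq R\}\), or on an annulus \(\{R\leq|\eta|\leq R'\}\subset Q_L\), are determined by their values on the boundary circles.
\item If \(0<m\leq R/40\) and \(\|\varphi-m\|<m/(2R)\), then there is a shallow solution \(h_L[\varphi]\) on \(Q_L\cap\{|\eta|\geq R\}\) with boundary values \(\varphi\). It is positive.
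\item On compact subsets of \(\{|\eta|>R\}\), the solution \(h_L[\varphi]\) depends continuously on \(\varphi\) in \(C^\infty\), and converges to \(h_\infty[\varphi]\) as \(L_1,L_2\to\infty\), uniformly in \(\varphi\). The map \(\varphi\mapsto h_\infty[\varphi]\) is \(C^1\) there. Its derivative is given by the solution of the linearised equation in \(H^1(e^{-f_\infty})\).
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let \(w\) be the difference of two such solutions, and let \(\|\cdot\|_2\) be the norm of \(L^2(e^{-f_L})\). The weight vanishes on \(\partial Q_L\), and \(\nabla f_L\cdot\eta\geq|\eta|^2/2\) by \eqref{eq:weight}. Integrating \(\operatorname{div}(w^2e^{-f_L}\eta)\) therefore gives the Hardy inequality \(\||\eta|w\|_2\leq5\|\nabla w\|_2\). Testing the difference of the equations with \(w\), we get
\begin{equation}\label{eq:energy}
0.98\|\nabla w\|_2^2\leq\tfrac12\|w\|_2^2+\tfrac1{200}\||\eta|w\|_2\|\nabla w\|_2\leq\tfrac12\|\nabla w\|_2^2 ,
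\end{equation}
so \(w=0\). If the boundary values differ, we subtract a compactly supported extension of them, and the same computation bounds the \(H^1\) norm of \(w\) in terms of its boundary values. All of this also applies to the equation linearised at a shallow solution.

(b) Let \(L\) be finite. In the variable \(x\in\R^{p+q}\), equation \eqref{eq:graph} is the case \(s=1\) of
\[
\Big(\delta_{ij}-s\frac{h_ih_j}{v^2}\Big)h_{ij}-\frac{x\cdot\nabla h}{2}+\frac h2=0,\qquad 0\leq s\leq1 .
\]
We look for invariant solutions on \(\{|\eta|\geq R,\ |x|\leq T\}\) with \(T\) large, and impose the Neumann condition on \(|x|=T\). We need a priori bounds.

Every positive multiple of \(|\eta|\) is a strict supersolution away from \(\partial Q_L\). Indeed, in the orbit space the second order terms contribute at most \(1/|\eta|\), while the other terms contribute
\[
-\frac1{|\eta|}\sum_i\frac{\eta_i^2L_i}{2(L_i+\eta_i)}<-\frac1{|\eta|}.
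\]
Moreover \(|\eta|\) has positive outward derivative on \(\partial Q_L\) and on \(|x|=T\), where the normal derivative of \(h\) vanishes. Considering the maxima of \(h/|\eta|\) and \((\min\varphi-h)/|\eta|\), we obtain
\[
\min\varphi\leq h\leq|\eta|\max\varphi/R.
\]
On \(R\leq|\eta|\leq R+1\), the functions \(\varphi(\vartheta)\pm3m(|\eta|-R)/R\) are then upper and lower barriers. To see this, note that their drift term has size at least \(\frac32m-O(m/R)\), and the remaining terms add up to \(\frac12m+O(m/R)\). So \(|\nabla h|\leq4m/R\) on \(|\eta|=R\).

Differentiating the equation in \(x\) shows that \(|\nabla h|^2\) is a subsolution of an elliptic operator with no zeroth order term. Its outward derivative on the sphere \(|x|=T\) is non-positive. Hence \(|\nabla h|\leq4m/R\leq1/10\) everywhere. The Leray--Schauder theorem and standard regularity theory \cite{GT} now give a solution, and we let \(T\to\infty\). Letting \(L_1,L_2\to\infty\) gives a solution for \(L=\infty\).

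(c) The gradient bound and local elliptic estimates make these solutions precompact on compact sets, uniformly in \(L\) and \(\varphi\). Limits are identified by (a). This gives continuity and convergence. For \(L=\infty\), difference quotients are bounded in \(H^1(e^{-f_\infty})\) by the proof of (a). They therefore converge to the unique solution of the linearised problem in that space, and this solution depends continuously on \(\varphi\).
\end{proof}

Let \(t\in[t_1,t_2]\). The end of \(S_t\) is a graph \(\xi=h_t(u)\). Since \(\kappa>0\) there, we have \(0<\partial_uh_t<h_t/(2(u-u^{-1}))\). So \(h_t\leq C\sqrt u\) and \(\partial_uh_t\leq C/\sqrt u\) for \(u\geq2\), uniformly in \(t\). We fix \(R\) so large that Lemma \ref{lem:exterior} applies, and that both \(h_t/u\) and \(\partial_uh_t\) are at most \(1/50\) for \(u\geq R\). The curvature of the end satisfies \(0<\kappa u'\leq1/u\), because \(Z<2\). It follows that a Jacobi field has finite energy if the corresponding variation of \(h_t\) lies in \(H^1(e^{-f_\infty})\).

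\begin{lem}\label{lem:truncated}
There exists \(R'>R\) with the following property for all \(t\in[t_1,t_2]\). Every Jacobi field on \(S_t\cap\{|\eta|\leq R'\}\) that is constant on the boundary and vanishes on the axis is zero.
\end{lem}
\begin{proof}
We expand in Fourier modes. The mode \(j=0\) is determined by its value on the axis, so it vanishes. The modes \(j\geq2\) vanish by Proposition \ref{prop:nondeg}. Suppose that there are non-trivial modes with \(j=1\) along a sequence \(R'\to\infty\), and normalise them so that \(w=1\) on the axis. By the linear form of \eqref{eq:energy}, they are bounded in \(H^1(e^{-f_\infty})\) on the end. A subsequence converges to a non-trivial solution of finite energy for some \(t\in[t_1,t_2]\). This contradicts Proposition \ref{prop:nondeg}.
\end{proof}

Let \(\mathcal X\) be the space of \(C^{2,1/2}\) functions of \(\vartheta\) with mean zero. For \(t\) near \([t_1,t_2]\), consider the disc obtained by following \(S_t\) from the axis until \(|\eta|=R'\). We deform it along a rotationally symmetric transverse vector field which equals \(\partial_\xi\) for \(|\eta|\geq R-1\). We ask that the displacement vanishes on the axis, and that on the boundary it equals \(\varphi\in\mathcal X\) plus a free constant. The linearised problem has index zero, and it has trivial kernel by Lemma \ref{lem:truncated}.

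For small \(\varphi\) and large \(L_1,L_2\), the implicit function theorem therefore gives embedded \(F_L\)-minimal discs \(S_L(t,\varphi)\). They depend smoothly on \(t\), \(\varphi\) and \(1/L_i\). Over the annulus \(R\leq|\eta|\leq R'\), such a disc is the graph of a shallow solution \(h^{\mathrm{in}}\). Let \(h^{\mathrm{out}}=h_L[h^{\mathrm{in}}|_{|\eta|=R}]\). On the circle \(|\eta|=R'\) we decompose
\[
h^{\mathrm{in}}-h^{\mathrm{out}}=d_L(t,\varphi)+\varphi-T_L(t,\varphi),\qquad d_L\in\R,\quad T_L\in\mathcal X .
\]
By Lemma \ref{lem:exterior}, the maps \((d_L,T_L)\) are continuous and compact, and they converge uniformly to \((d_\infty,T_\infty)\). By symmetry \(T_\infty(t,0)=0\). The derivative \(K_t=\partial_\varphi T_\infty(t,0)\) is a compact operator which depends continuously on \(t\).

\begin{lem}\label{lem:matching}
There exist \(t_-<t_1\) and \(t_+>t_2\) such that \(I-K_t\) is invertible for \(t\in[t_-,t_+]\), and \(d_\infty(t_-,0)>0>d_\infty(t_+,0)\).
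\end{lem}
\begin{proof}
Let \(t\in[t_1,t_2]\). When \(\varphi=0\) and \(L=\infty\), we have \(h^{\mathrm{out}}=h_t\) by uniqueness. Suppose that \(K_t\varphi=\varphi\). The corresponding inner and outer Jacobi fields agree on both boundary circles of the annulus, and hence on the whole annulus. They form a Jacobi field of finite energy with no mode \(j=0\). By Proposition \ref{prop:nondeg}, \(\varphi=0\). So \(I-K_t\) is invertible for \(t\) in a neighbourhood of \([t_1,t_2]\). We choose \(t_-\in\Ac\) and \(t_+\in\Bc\) in this neighbourhood.

Now let \(t=t_\pm\), \(\varphi=0\) and \(L=\infty\). We continue \(h^{\mathrm{in}}\) for as long as the profile is a graph over \(u\). Both \(h^{\mathrm{in}}\) and \(h^{\mathrm{out}}\) are radial, and their angles \(\beta=\arctan\partial_uh\) satisfy
\[
\partial_u\beta=(u-u^{-1})\tan\beta-h/2.
\]
Since \(h^{\mathrm{out}}\) is positive for all \(u\geq R\), this equation forces \(\beta^{\mathrm{out}}>0\). Let \(d=h^{\mathrm{in}}-h^{\mathrm{out}}\) and \(\gamma=\beta^{\mathrm{in}}-\beta^{\mathrm{out}}\). Then
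\[
d(R)=0,\qquad \partial_u(\gamma-d)=(u-u^{-1}-1)\,\partial_ud-d/2 .
\]
Also \(\partial_ud\) has the same sign as \(\gamma\), and \(|\partial_ud|\geq|\gamma|\). So either \(\gamma\geq d\geq0\) throughout, or \(\gamma\leq d\leq0\) throughout, and \(d(R')=0\) only if \(d\equiv0\).

If \(d(R')\geq0\), then \(\beta^{\mathrm{in}}\geq\beta^{\mathrm{out}}>0\), so \(t\notin\Bc\). If \(d(R')\leq0\), then \(\beta^{\mathrm{in}}\leq\beta^{\mathrm{out}}<\pi/2\), so \(t\notin\Ac\). This gives the required signs.
\end{proof}

We can now prove our main results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(\Pi\) be the nearest point projection from \(\R\) onto \([t_-,t_+]\). On \([t_-,t_+]\times\{\|\varphi\|\leq\varepsilon\}\), consider the continuous compact map
\[
(t,\varphi)\longmapsto\Big(\Pi\big(t+d_L(t,\varphi)\big),\ (I-K_t)^{-1}\big(T_L(t,\varphi)-K_t\varphi\big)\Big).
\]
We have \(T_\infty(t,\varphi)-K_t\varphi=o(\|\varphi\|)\), uniformly in \(t\). We first take \(\varepsilon\) small, and then \(p_0\) large. For all \(p,q\geq p_0\), the map sends its domain into itself, and \(d_L(t_-,\varphi)>0>d_L(t_+,\varphi)\). By Schauder's theorem it has a fixed point. The signs of \(d_L\) exclude \(t=t_\pm\), so \(d_L=0\) and \(T_L=\varphi\) at the fixed point.

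Thus \(h^{\mathrm{in}}\) and \(h^{\mathrm{out}}\) agree on both boundary circles of the annulus. By Lemma \ref{lem:exterior}(a), they agree on the annulus. The union of \(S_L(t,\varphi)\) and the graph of \(h^{\mathrm{out}}\) is an embedded \(F_L\)-minimal surface \(S\). It generates a smooth, properly embedded self-shrinker \(\Sigma\).

The part of \(S\) in \(\{|\eta|\leq R\}\) is a closed disc, and the rest is a graph. So there is a diffeomorphism \(S\to Q_L\) which equals the projection for \(|\eta|\geq R\). Over the disc every orbit is \(\Sb^{p-1}\times\Sb^{q-1}\), and so this map lifts to a diffeomorphism \(\Sigma\to\R^{p+q}\). If \(t_\pm\) are close to \([t_1,t_2]\), \(\varepsilon\) is small and \(p_0\) is large, the fold persists. Some line parallel to the \(\xi\)-axis then meets \(\Sigma\) transversally in three points, so \(\Sigma\) is not a hyperplane. This proves (1).

For (2), only the asymptotic cone remains. The function \(\sqrt{-\tau}\,h^{\mathrm{out}}(x/\sqrt{-\tau})\) solves graphical mean curvature flow on \(\{|x|\geq C\sqrt{-\tau}\}\) and has slope at most \(1/10\). The interior estimates of \cite{EH91} bound all its derivatives on compact subsets of \(\{x\neq0\}\) as \(\tau\uparrow0\). It therefore converges smoothly there to a function \(h_0\) which is homogeneous of degree one.
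\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Let \(M_\tau=\sqrt{-\tau}\,\Sigma\) for \(\tau<0\), and let \(M_0\) be the graph of the Lipschitz function \(h_0\). By \cite{EH91}, a Lipschitz entire graph has an evolution by smooth entire graphs for all \(\tau>0\). This evolution is smooth down to \(\tau=0\) wherever the initial graph is smooth. The only singular point is the space-time origin, where the curvature blows up because \(\Sigma\) is not flat.
\end{proof}

\begin{rem}[Low dimensions]
The number \(p_0\) comes from a compactness argument, and we have no explicit bound for it. Taking products with \(\R\) shows that if planarity fails in one dimension, then it fails in all higher dimensions. By Theorem \ref{thm:main} and \cite{Bre16}, there is therefore a finite \(n_*\geq3\) such that planarity holds for self-shrinkers in \(\R^{n+1}\) exactly when \(n<n_*\). We do not know the value of \(n_*\).
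\end{rem}

\end{document}
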